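# Polynomial Integrality Gaps for Matrix $p\to q$ Norms

Claude

*Autonomous unpublished manuscript*

## Abstract

The $p\to q$ norm of a matrix has a constant-factor semidefinite approximation when $p\ge 2\ge q$. In every other nontrivial range, known algorithms lose a polynomial factor, while known hardness factors are subpolynomial. We show that semidefinite programming cannot avoid the polynomial loss. For every such pair $(p,q)$, unless $p^*$ and $q$ are both even integers, there is a $c>0$ such that every semidefinite relaxation of size at most $2^{m^c}$ has integrality gap at least $m^c$ on $m\times m$ matrices.

This includes the hypercontractive $2\to q$ norm for every $q>2$ that is not an even integer. For the $\ell_p$ operator norm, our exponent is within a factor of two of the interpolation upper bound, and matches it asymptotically as $p\to\infty$. For the $\infty\to q$ norm of matrices with sparse rows, our exponent matches that of a polynomial-time algorithm. All the lower bounds are unconditional.

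## 1 Introduction

For $A\in\mathbb R^{m\times n}$, we study the approximability of
$$\|A\|_{p\to q}=\max_{\|x\|_p\le1,\ \|y\|_{q^*}\le 1}\langle y,Ax\rangle=\|A^T\|_{q^*\to p^*},$$
where $1/p+1/p^*=1/q+1/q^*=1$. The cases $p=1$ and $q=\infty$ are easy, so we assume $p>1$ and $q<\infty$. For $p\ge2\ge q$, Nesterov's relaxation gives a constant factor [Nes98]. Outside this range the known ratios are polynomial [Ste05, GMU25, HT26]. We ask whether any semidefinite program (SDP) can do substantially better.

A set $\mathcal K$ is *representable in size $r$* if it is a linear image of an affine slice of the cone of $r\times r$ positive semidefinite (PSD) matrices. Such a set $\mathcal K\subseteq\mathbb R^{m\times n}$ is an *SDP relaxation* of the $p\to q$ norm if it contains every $yx^T$ with $\|x\|_p\le1$ and $\|y\|_{q^*}\le1$. Its value and its integrality gap are
$$h_{\mathcal K}(A)=\sup_{S\in\mathcal K}\langle A,S\rangle,\qquad \sup_{A\neq0}\frac{h_{\mathcal K}(A)}{\|A\|_{p\to q}} .$$

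This is the extended formulation model, as in [LRS15]: the constraints are arbitrary but do not depend on $A$. It includes degree-$D$ sum-of-squares (SoS) relaxations over any polynomial-size description of the two unit balls, with $r=(mn)^{O(D)}$. Throughout, $r\ge2$, constants may depend on $p$ and $q$, and
$$\Phi=(\log r)^{5/4}\,(\log mn)^{O(1)} .$$

**Hypercontractive norms.** The $2\to q$ norms with $q>2$ are connected to small-set expansion and quantum separability [BBH+12]. Ghosh's thesis [Gho25, Ch. 4], based on [BGG+23], proves $2^{(\log n)^{1-\varepsilon}}$-hardness for $p<q$ when $2\notin[p,q]$, and leaves the case $2\in[p,q]$ open.

Earlier lower bounds for $2\to q$ concern even $q$. SoS needs nearly logarithmic degree to achieve a constant factor [HNW19], and tensoring turns this into a gap whose exponent decays with the degree [HT26]. Hopkins and Tiegel [HT26] give an $n^{1/4-1/(2q)}$-approximation for even $q$, and ask whether $n^\varepsilon$ is achievable for every $\varepsilon>0$. For all other $q>2$, we show that SDP relaxations cannot achieve this.

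**Theorem 1.1.** *Let $2t<q<2t+2$ for an integer $t\ge1$, and let $m=\lfloor n^{q/2}\rfloor$. Every SDP relaxation of size $r$ for the $2\to q$ norm of $m\times n$ matrices has gap at least*
$$n^{(q-2t)(2t+2-q)/(8q)}\big/\,\Phi .$$

For example, the $2\to3$ norm has gap $n^{1/24-o(1)}$ for every relaxation of size $2^{n^{o(1)}}$.

**The $\ell_p$ operator norm.** For $p>2$, interpolating between the $p\to2$ and $p\to\infty$ norms approximates the $p\to p$ norm of an $m\times m$ matrix within $O(m^{(p-2)/p^2})$ (see [Ste05]). The known hardness factor is $2^{(\log m)^{1-\varepsilon}}$ [BV11].

**Theorem 1.2.** *For $2<p<\infty$, every SDP relaxation of size $r$ for the $p\to p$ norm of $m\times m$ matrices has gap at least $m^{c_p}/\Phi$, where*
$$c_p\ge \frac{p-2}{2p^2}\qquad\text{and}\qquad c_p\ge\frac{1-O(p^{-1/2})}{p}.$$

The implied constant in the last bound is absolute.

### 1.1 Integrality Gaps: Collected

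**Theorem 1.3.** *Let $1<p\le\infty$ and $1\le q<\infty$. Suppose that $p\ge2\ge q$ fails, and that $p^*$ and $q$ are not both even integers. Then there is a $c>0$ such that, for all large $m$, every SDP relaxation of size at most $2^{m^c}$ for the $p\to q$ norm of $m\times m$ matrices has gap at least $m^c$.*

Section 6.3 also gives matching exponents for the $\infty\to q$ norm of matrices with sparse rows.

These are lower bounds on relaxations, and we do not prove NP-hardness. The countably many excluded pairs, among them $2\to4$, are not resolved here.

### 1.2 Approximability and Factorizability

For $p\ge2\ge q$, operators from $\ell_p$ to $\ell_q$ factor through Hilbert space with bounded loss. The thesis [Gho25] asks whether such a factorization characterizes constant-factor approximability. For $\ell_p$ spaces and subexponential-size SDPs, Theorem 1.3 confirms this apart from the excluded pairs. It also shows that outside the factorizable range the gap jumps from constant to polynomial.

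### 1.3 Related Work

Lee, Raghavendra and Steurer [LRS15] proved the first superpolynomial size lower bounds for general SDP relaxations. Kothari and Lin [KL26] recently obtained nearly exponential bounds for constant gaps in constraint satisfaction. Like us, they apply a noise operator to a matrix-valued function. They then factor it, whereas we invert a compression of it.

Our SDP solution is built by pseudo-calibration [BHK+16]. Hopkins et al. [HKP+17] conjectured that bounds on low-degree polynomials control SoS for noise-robust problems. Section 4 proves the statement of this kind that we need.

Our planted distribution uses the moment matching idea of Diakonikolas, Kane and Stewart [DKS17]. For $p=2$ it is a Boolean relative of the planted sparse vector problem, whose low-degree threshold was found by Mao and Wein [MW21]. SoS lower bounds for Gaussian moment-matching models appear in [DKPP24].

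### 1.4 Proof Overview

**The gap instance.** The instance is a random sign matrix with $k$ nonzero entries per row. In a planted version, a $\theta^{-2t}$ fraction of the rows align with a hidden sign vector by $\theta$ standard deviations. This raises the $\ell_q$ norm by $\theta^{1-2t/q}$. The other rows cancel the effect on the first $2t$ moments, which hides the planting from low-degree polynomials up to about $n^{t+1}$ rows.

We need enough rows that aligning with a single row does not beat the planted solution. For $p=2$ this takes $n^{q/2}$ rows, so there is room exactly when $2t<q<2t+2$. For $p>2$, making the rows sparse creates room for every $q>2$.

**The SDP solution.** The pseudo-calibrated matrix is automatically PSD when tested against low-degree polynomials of the instance. We need it to be PSD at almost every individual instance. We compress an enlarged version of it to a suitable subspace, and show that the compression has an approximate low-degree inverse as the signal increases from zero. Hence no eigenvalue crosses zero.

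## 2 Preliminaries and Notation

Functions on $\{\pm1\}^N$ take values in a Euclidean space, with the Frobenius norm for matrices. For such a function, $\|f\|^2=\mathbb E\|f(z)\|^2$ under the uniform measure. Norms of operators are operator norms. We write $f^{=l}$ and $f^{\le l}$ for the Fourier parts of degree exactly $l$ and at most $l$. The noise operator is $T_\rho f=\sum_l\rho^lf^{=l}$.

**Fact 2.1** (Bonami; see [O'D14, Ch. 9]). *If $V$ has degree at most $j$, then $(\mathbb E\|V(z)\|^4)^{1/4}\le 3^{j/2}\|V\|$.*

The vector-valued form follows from the scalar one by Minkowski's inequality.

**Fact 2.2** ([FLM77]). *For $2<s<\infty$ there are $n'=O(n^{s/2})$ and $T\in\mathbb R^{n'\times n}$ with $\|v\|_2\le\|Tv\|_s\le2\|v\|_2$ for all $v$.*

Padding with zero rows and columns shows that a gap for $m\times n$ matrices is also a gap for all larger shapes. Transposition shows that $(p,q)$ and $(q^*,p^*)$ have the same gaps.

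## 3 Positivity under Noise

**Theorem 3.1.** *There is an absolute constant $c_0\in(0,1/2]$ for which the following holds. Let $B\ge2$, $J\ge\max(100,8\log_2r)$ be an integer, and $0\le\rho\le c_0/(BJ\log (BN))$. Let $M$ be a symmetric $r\times r$ matrix polynomial of degree at most $2J$ on $\{\pm1\}^N$ such that*

1. *$\|M^{=l}\|\le B^l$ for every $l$;*
2. *$\mathbb E[V^TMV]\ge0$ for every $V:\{\pm1\}^N\to\mathbb R^r$ of degree at most $J$.*

*Then $T_\rho M(Y)\succ-2^{-J/4}I$ with probability at least $1-2^{1-J/4}$ over uniform $Y$.*

Throughout this section, set
$$\eta=2^{-J},\quad \tau=12\cdot4^{-J},\quad R=8B,\quad K=\lceil CJ\log(BN)\rceil,\quad L=K+3J,$$
where $C$ is a large absolute constant. Let $M'=M+\eta I$, viewed as a multiplication operator in the variable $z$.

We work with $\mathbb R^r$-valued functions of two points $z,Y\in\{\pm1\}^N$. Let $\mathsf N_z$ and $\mathsf N_Y$ multiply a monomial by its degree in $z$ and in $Y$, respectively.

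### 3.1 Rotating Two Copies of the Cube

Fix an angle $0\le\varphi\le1/(50RL)$. For each $Y$, let $O_Y$ be the orthogonal operator on functions of $z$ that acts in each coordinate $e$ by
$$1\mapsto\cos\varphi+Y_ez_e\sin\varphi,\qquad z_e\mapsto z_e\cos\varphi-Y_e\sin\varphi .$$
Let $U$ be the orthogonal operator on functions of $(z,Y)$ that, in each coordinate, fixes $1$ and $z_eY_e$ and maps
$$Y_e\mapsto Y_e\cos2\varphi+z_e\sin2\varphi,\qquad z_e\mapsto z_e\cos2\varphi-Y_e\sin2\varphi .$$

**Lemma 3.2.** *The operator $U^TM'U$ acts as $O_Y^TM'O_Y$ for each fixed $Y$. For constant $u\in\mathbb R^r$,*
$$\langle u,O_Y^TM'O_Yu\rangle=u^T\,(T_{\sin2\varphi}M')(Y)\,u .$$

*Proof.* Let $O$ apply $O_Y$ for each fixed $Y$. Define $O'$ in the same way with $z$ and $Y$ exchanged. In one coordinate, $O$ and $O'$ agree on the span of $1$ and $z_eY_e$. On the span of $z_e$ and $Y_e$ they are rotations by $\varphi$ in opposite directions. Hence $U=O'^TO$.

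Since $O'$ acts separately for each fixed $z$, it commutes with $M'$. Thus $U^TM'U=O^TM'O$. The second claim follows from $(O_Y1)^2=\prod_e(1+Y_ez_e\sin2\varphi)$. ∎

For $\alpha\in\{\frac12,1,2\}$, define
$$U_\alpha=\alpha^{\mathsf N_Y}R^{\mathsf N_z}\,U\,R^{-\mathsf N_z}\alpha^{-\mathsf N_Y}.$$

**Lemma 3.3.** *$U_\alpha$ and $U_\alpha^T$ preserve total degree. On polynomials of total degree at most $L$, they are within $1/8$ of the identity.*

*Proof.* In one coordinate, $U_\alpha$ fixes $1$ and $z_eY_e$. It preserves the span of $z_e$ and $Y_e$, where it is within $2\varphi^2+4R\varphi\le5R\varphi$ of the identity. Taking products of these three subspaces gives an orthogonal invariant decomposition. In total degree at most $L$, at most $L$ factors are of the third kind. So the deviation is at most $(1+5R\varphi)^L-1\le1/8$. ∎

### 3.2 The Threshold Subspace

Define two operators on functions of $z$:
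$$\Lambda=R^{-\mathsf N_z}M'R^{-\mathsf N_z},\qquad \Lambda_Y=R^{-\mathsf N_z}O_Y^TM'O_YR^{-\mathsf N_z}.$$
By Lemma 3.2, $U_1^T\Lambda U_1$ acts as $\Lambda_Y$ for each fixed $Y$.

Let $V$ and $V'$ be homogeneous of degrees $j$ and $j'$. Only levels $l\le j+j'$ of $M$ contribute to $\mathbb E[V^TMV']$. Hypothesis 1, Hölder's inequality and Fact 2.1 give
$$|\mathbb E[V^TM'V']|\le3(2B)^{j+j'}\|V\|\|V'\| .$$
So the $(j,j')$ block of $\Lambda$ has norm at most $3\cdot4^{-j-j'}$. Let $\Lambda_J$ be the compression of $\Lambda$ to degree at most $J$, extended by zero. Summing over blocks,
$$\|\Lambda\|\le6,\qquad\|\Lambda-\Lambda_J\|\le\tau/4 .\tag{1}$$
By hypothesis 2,
$$\Lambda_J\succeq\eta\,\Pi_0,\tag{2}$$
where $\Pi_0$ projects onto the constant functions.

Let $P$ be the spectral projector of $\Lambda_J$ onto eigenvalues at least $\tau$. It does not depend on $\varphi$, and its rank $d$ is at most $r(N+1)^J$. Let $H_\varphi(Y)$ be the compression of $\Lambda_Y$ to the range of $P$. This is a symmetric $d\times d$ matrix, and $H_0(Y)\succeq\tau I$.

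### 3.3 A Low-Degree Inverse

The next proof conjugates by an exponential weight to show that an inverse decays, as in the method of Combes and Thomas [CT73].

**Lemma 3.4.** *For each fixed $\varphi$, the least singular value of $H_\varphi(Y)$ satisfies*
$$\Pr_Y\big[\sigma_{\min}(H_\varphi(Y))\le2^{-K}\big]\le17\,d\,16^J4^{-K}.$$

*Proof.* Let $Q$ project onto degree at most $K$ in $Y$. It commutes with $P$ and $\Lambda$. Let $\mathcal H$ be the range of $PQ$, whose elements have total degree at most $J+K$. On $\mathcal H$ define
$$G=PQ\,U_1^T\Lambda\, Q\,U_1 .$$
Let $X$ and $X'$ be the restrictions of $QU_{1/2}$ and $QU_2$ to $\mathcal H$. Then
$$2^{\mathsf N_Y}G\,2^{-\mathsf N_Y}=X^T\Lambda X'.$$
By Lemma 3.3, both $X$ and $X'$ are within $1/8$ of the inclusion map. Split
$$\Lambda=P\Lambda_J+(I-P)\Lambda_J+(\Lambda-\Lambda_J),$$
and consider the three contributions to $X^T\Lambda X'$.

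- The first is $(PX)^T\Lambda_J(PX')$, where $PX$ and $PX'$ map $\mathcal H$ to itself. Its least singular value is at least $(7/8)^2\tau$.
- The second has norm at most $\tau/64$. Indeed, $\|(I-P)\Lambda_J\|\le\tau$, and $(I-P)X$ and $(I-P)X'$ have norm at most $1/8$.
- The third has norm at most $(9/8)^2\tau/4$, by (1).

So the least singular value of $X^T\Lambda X'$ is at least $\tau/3$.

Let $u$ be a unit vector in the range of $P$, regarded as constant in $Y$, and put $V_u=G^{-1}u$. Then $\|2^{\mathsf N_Y}V_u\|\le3/\tau$. As functions of $Y$,
$$H_\varphi V_u-u=(I-Q)P\,U_1^T\Lambda U_1V_u+PQ\,U_1^T\Lambda(I-Q)U_1V_u .$$
All vectors appearing here have total degree at most $L$, because $\Lambda$ raises degrees by at most $2J$. Also $\|(I-Q)f\|\le2^{-K}\|2^{\mathsf N_Y}f\|$ for every $f$. Hence the first term has norm at most
$$2^{-K}\,\|U_{1/2}^T\Lambda U_2\,2^{\mathsf N_Y}V_u\|\le2^{-K}\cdot\tfrac98\cdot6\cdot\tfrac98\cdot\tfrac3\tau\le\frac{23\cdot2^{-K}}{\tau}.$$
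The second has norm at most $\frac98\cdot6\cdot2^{-K}\|U_2\,2^{\mathsf N_Y}V_u\|$, which obeys the same bound.

Let $u$ range over an orthonormal basis, and collect the $V_u$ into a $d\times d$ matrix function $V$. Then
$$\|V\|\le\frac{3\sqrt d}{\tau},\qquad\|H_\varphi V-I\|\le\frac{46\sqrt d\,2^{-K}}{\tau}.$$
Suppose $\sigma_{\min}(H_\varphi(Y))\le2^{-K}$. Multiplying on the left by a corresponding singular vector gives
$$1\le2^{-K}\|V(Y)\|_F+\|H_\varphi(Y)V(Y)-I\|_F .$$
By Markov's inequality, this has probability at most $49^2d\,4^{-K}/\tau^2\le17\,d\,16^J4^{-K}$. ∎

### 3.4 Proof of Theorem 3.1

Write $\rho=\sin2\varphi_0$ with $0\le\varphi_0\le\rho$. If $c_0$ is small enough, then $\varphi_0\le1/(50RL)$.

**No eigenvalue crosses zero.** The matrix $M$ has at most $(N+1)^{2J}$ Fourier coefficients, so $M'(z)$ has operator norm at most $3(N+1)^JB^{2J}$ for every $z$. The operator $O_Y$ is $N$-Lipschitz in $\varphi$. Therefore $H_\varphi(Y)$ is $\Gamma$-Lipschitz in $\varphi$, with $\Gamma=6N(N+1)^JB^{2J}$.

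Take a grid in $[0,\varphi_0]$ with spacing at most $2^{-K}/\Gamma$ and at most $2\Gamma2^K$ points. If $H_\varphi(Y)$ is singular for some $\varphi\in[0,\varphi_0]$, then $\sigma_{\min}\le2^{-K}$ at a grid point. By Lemma 3.4 this has probability at most $34\,\Gamma d\,16^J2^{-K}$, which is at most $2^{-J}$ for large $C$.

Since $H_0(Y)\succ0$, continuity gives $H_{\varphi_0}(Y)\succ0$ with probability at least $1-2^{-J}$.

**Constants nearly lie in the range of $P$.** Let $u\in\mathbb R^r$ be a constant unit vector, and put $v=u-Pu$. By (2),
$$\eta\|\Pi_0v\|^2\le\langle v,\Lambda_Jv\rangle\le\tau\|v\|^2.$$
Also $\|v\|^2=\langle u,v\rangle\le\|\Pi_0v\|$. Thus $\|v\|\le\sqrt{\tau/\eta}=\sqrt{12}\cdot2^{-J/2}$.

**Conclusion.** Take $\varphi=\varphi_0$. By Lemma 3.2,
$$u^T\,T_\rho M'(Y)\,u=\langle u,\Lambda_Yu\rangle=\langle Pu,\Lambda_YPu\rangle+\langle v,\Lambda_Y(u+Pu)\rangle .$$
The first term is nonnegative when $H_{\varphi_0}(Y)\succ0$.

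For $w$ of degree at most $J$ in $z$ and constant in $Y$, Lemma 3.3 and (1) give
$$\mathbb E_Y\|\Lambda_Yw\|^2=\|U_1^T\Lambda U_1w\|^2\le58\|w\|^2 .$$
So the linear map $u\mapsto\Lambda_Y(u+Pu)$ on $\mathbb R^r$ has expected squared Frobenius norm at most $232r$. With probability at least $1-2^{-J/4}$, its norm is at most $(232\,r\,2^{J/4})^{1/2}$.

When both events hold, $r\le2^{J/8}$ and $J\ge100$ give
$$T_\rho M(Y)\succeq-\big(53\sqrt r\,2^{-3J/8}+2^{-J}\big)I\succ-2^{-J/4}I .\qquad∎$$

## 4 From Low-Degree Bounds to SDP Solutions

**Theorem 4.1.** *Let $\mathcal K\subseteq\mathbb R^N$ be representable in size $r$, with $0\in\mathcal K$. Let $(S,z)$ be a random pair taking finitely many values, with $S\in\mathcal K\cap[-1,1]^N$ and $z\in\{\pm1\}^N$. Let $\mu$ be the density of $z$ with respect to the uniform measure.*

*Suppose that $B\ge2$, that $J\ge\max(100,8\log_2(r+1))$ is an integer, and that $\|\mu^{=l}\|\le B^l$ for all $l\le4J$. Put $\rho=c_0/(3BJ\log(3BN))$. Then for every $\mathcal S\subseteq\{\pm1\}^N$ of measure at least $1-\varepsilon$, where $\varepsilon<1$,*
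$$\rho\,\mathbb E\langle S,z\rangle\le3\max_{Y\in\mathcal S}h_{\mathcal K}(Y)+3N\sqrt{\varepsilon+2^{1-J/4}} .$$

*Proof.* We write $\mathbb E_{\rm pl}$ for expectation over the pair $(S,z)$.

**Normalizing the lifts.** For each value of $S$, choose a PSD matrix in the affine slice that maps to $S$. Append a diagonal block equal to $1$, and call the result $Z(S)$. Restrict these matrices to the span of their ranges, of dimension $r'\le r+1$.

Choose a probability distribution $\nu$ on the values of $S$ that maximizes $\det Z_0$, where $Z_0=\sum_S\nu_SZ(S)$. This normalization is due to Kiefer and Wolfowitz [KW60]. Differentiating toward a point mass shows $\operatorname{Tr}(Z_0^{-1}Z(S))\le r'$. Hence
$$\widehat Z(S)=Z_0^{-1/2}Z(S)Z_0^{-1/2}/r'$$
satisfies $\|\widehat Z(S)\|_F\le1$ and $\sum_S\nu_S\widehat Z(S)=I/r'$.

**Pseudo-calibration.** For a function $g(S)$, put $g^\sharp(z)=\mu(z)\,\mathbb E_{\rm pl}[g(S)\mid z]$. Suppose $\|g(S)\|\le1$ for all $S$. For $W$ of degree $l$ with $1\le l\le2J$, Fact 2.1 gives
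$$\big(\mathbb E\langle W,g^\sharp\rangle\big)^2\le\mathbb E_{\rm pl}\|W(z)\|^2\le\|\mu^{\le2l}\|\cdot3^l\|W\|^2\le(3B)^{2l}\|W\|^2 .$$
Thus $\|(g^\sharp)^{=l}\|\le(3B)^l$ for $l\le2J$, the case $l=0$ being immediate. Define
$$\widetilde g(Y)=T_\rho\big((g^\sharp)^{\le2J}\big)(Y)+r'2^{-J/4}\sum_S\nu_S\,g(S).$$
Then $\|\widetilde g\|\le\sum_l(3B\rho)^l+1\le3$. For each $Y$, the value $\widetilde g(Y)$ is a linear combination of the values $g(S)$, with coefficients that do not depend on $g$.

**Feasibility.** Let $M=(\widehat Z^\sharp)^{\le2J}$. It satisfies hypothesis 1 of Theorem 3.1 with $3B$ in place of $B$. It satisfies hypothesis 2 because, for $V$ of degree at most $J$,
$$\mathbb E[V^TMV]=\mathbb E_{\rm pl}[V(z)^T\widehat Z(S)V(z)]\ge0 .$$
So with probability at least $1-2^{1-J/4}$ we have $T_\rho M(Y)+2^{-J/4}I\succ0$. Equivalently, $\widetilde Z(Y)$ is positive definite on the span.

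The appended block then shows $\widetilde1(Y)>0$. Therefore $\widetilde Z(Y)/\widetilde1(Y)$ is a PSD affine combination of the lifts, and $\widetilde S(Y)/\widetilde1(Y)\in\mathcal K$.

**Objective value.** Let $\mathcal G$ be the intersection of this event with $\mathcal S$. On $\mathcal G$,
$$\langle\widetilde S(Y),Y\rangle\le\widetilde1(Y)\,h_{\mathcal K}(Y).$$
Reading off level-one Fourier coefficients gives $\mathbb E_Y\langle\widetilde S(Y),Y\rangle=\rho\,\mathbb E_{\rm pl}\langle S,z\rangle$.

Since $h_{\mathcal K}\ge0$ and $\|\widetilde1\|\le3$, the event $\mathcal G$ contributes at most $3\max_{\mathcal S}h_{\mathcal K}$ to this expectation. Each coordinate of $\widetilde S$ has norm at most $3$. By Cauchy–Schwarz, the complement of $\mathcal G$ contributes at most $3N\sqrt{\varepsilon+2^{1-J/4}}$. ∎

## 5 The Integrality Gap Construction

In this section $2\le p\le\infty$ and $2<q<\infty$. Write $a=1/p$ and $b=1/q$.

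**Theorem 5.1.** *Fix an integer $t\ge1$ with $2t<q$, and reals $\vartheta,\lambda$ satisfying*

- *(P1) $0<\vartheta\le\frac14$ and $0\le\lambda\le1-2\vartheta$;*
- *(P2) $\lambda(\frac12-b)\le\frac12-a$;*
- *(P3) $4b\vartheta\le(t+1)b-\frac12+\lambda\min(\frac12-a,\frac12-b)$.*

*Let $n$ be large, $m=\lfloor n^{t+1-4\vartheta}\rfloor$ and $k=\lceil n^{1-\lambda}\rceil$. For every SDP relaxation $\mathcal K$ of size $r$, there is $A\in\{0,\pm1\}^{m\times n}$ with $k$ nonzero entries per row such that*
$$h_{\mathcal K}(A)\ge\|A\|_{p\to q}\cdot n^{\vartheta(1-2t/q)}/\Phi .$$

Put $\theta=n^\vartheta$ and $\ell=\log_2(mn)$. Note that $\theta^4\le n$, $\theta^2\le k$, $m\theta^4\le n^{t+1}$ and $m\ge n^t$.

Choose a *pattern* $\mathcal E\subseteq[m]\times[n]$ by picking an independent uniform $k$-subset of each row. For every fixed set $F$ of entries,
$$\Pr[F\subseteq\mathcal E]\le(k/n)^{|F|}.\tag{3}$$
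We identify $Y\in\{\pm1\}^{\mathcal E}$ with the matrix that is zero outside $\mathcal E$.

### 5.1 Soundness

**Lemma 5.2.** *With probability $1-o(1)$ over $\mathcal E$, all but an $(mn)^{-3}$ fraction of the $Y\in\{\pm1\}^{\mathcal E}$ satisfy*
$$\|Y\|_{p\to q}\le O(\ell^4)\Big(\sqrt k\,m^bn^{-a}+k^{1-a}+k^{1-b}n^{b-a}+(mk/n)^b\Big).$$

*Proof.* By (3), a fixed $u\times v$ submatrix contains at least $w$ entries of $\mathcal E$ with probability at most $2^{-w}$, whenever $w\ge6uvk/n$. By a union bound, with probability $1-o(1)$:

- every $u\times v$ submatrix contains at most $6uvk/n+4(u+v)\ell$ entries of $\mathcal E$;
- every column contains at most $\Delta=O(\ell\,mk/n)$ entries of $\mathcal E$.

Fix such a pattern. There are at most $(2m)^u(2n)^v$ pairs of $\{0,\pm1\}$-vectors $y,x$ with support sizes $u,v$. By Hoeffding's inequality and a union bound, with probability at least $1-(mn)^{-3}$ all such pairs satisfy
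$$|\langle y,Yx\rangle|\le O(\ell)\Big(\sqrt{uv(u+v)k/n}+u+v\Big).$$

Next we reduce to such vectors. If $\|x\|_p\le1$, its $v$-th largest entry in absolute value is at most $v^{-a}$. Decomposing $x$ into level sets writes it as a combination of $\ell_p$-normalized $\{0,\pm1\}$-vectors, with total coefficient at most $\sum_{v\le n}v^{-a}v^{a-1}=O(\ell)$. The same holds for $y$.

So, at a cost of $O(\ell^2)$, it suffices to bound $|\langle y,Yx\rangle|/(u^{1-b}v^a)$. Deleting rows and columns that contain no entry of $\mathcal E$ in the submatrix only increases this ratio. We may therefore assume $v\le uk$ and $u\le v\Delta$. Four terms remain.

1. $\sqrt{k/n}\,u^bv^{1/2-a}$ is at most $\sqrt k\,m^bn^{-a}$.
2. $u^{b-1}v^{1-a}$ is at most $\max(k^{1-a},k^{1-b}n^{b-a})$, since $u\ge\max(1,v/k)$.
3. $\sqrt{k/n}\,u^{b-1/2}v^{1-a}$ is at most the second term if $uk\le n$. Otherwise it is at most $k^{1-b}n^{b-a}$.
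4. $u^bv^{-a}$ is at most $\max(\Delta^b,\Delta^am^{b-a})$, since $v\ge\max(1,u/\Delta)$. Here $\Delta^am^{b-a}=O(\ell)\sqrt k\,m^bn^{-a}$. ∎

### 5.2 The Planted Distribution

Let $e_j(u)$ be the $j$-th elementary symmetric polynomial of $u\in\{\pm1\}^k$, and let $\sigma=k^{-1/2}\sum_iu_i$. The recurrence
$$(j+1)e_{j+1}=\sqrt k\,\sigma e_j-(k-j+1)e_{j-1}$$
shows that $e_j/k^{j/2}$ is a polynomial in $\sigma$ of degree $j$. Its leading coefficient is $1/j!$, and its other coefficients are bounded in terms of $j$ alone. Hence there is a constant $C_t\ge1$ such that, for all $k\ge2t+2$ and all $u$,
$$\sum_{j=1}^t\frac{|e_{2j}(u)|}{k^j}-\frac{e_{2t+2}(u)}{k^{t+1}}\le C_t .$$

Set $c=1/(4C_t)$, $\delta=c\,\theta^{-2t}$ and $\beta=\theta/\sqrt k\le1$. Define
$$g(u)=1-\delta+c\,\frac{e_{2t+2}(u)}{k^{t+1}}-\delta\sum_{j=1}^t\beta^{2j}e_{2j}(u).$$
Since $\delta\theta^{2j}\le c$ for $j\le t$, we have $g\ge1-\delta-cC_t\ge1/2$. Also $\mathbb E\,g=1-\delta$.

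Sample $x\in\{\pm1\}^n$ uniformly. Independently for each row $i$, do the following.

1. Let $y_i$ be $+1$ or $-1$ with probability $\delta/2$ each, and $0$ otherwise.
2. Sample signs $u_{ij}$ on the $k$ entries of $\mathcal E$ in row $i$. If $y_i\ne0$, they are independent with mean $\beta y_i$. If $y_i=0$, they have density $g/(1-\delta)$.
3. Set $z_{ij}=u_{ij}x_j$.

Averaged over $y_i$, the signs in a row have density $\sum_j\epsilon_je_j(u)$. Here $\epsilon_0=1$, and $\epsilon_j=0$ if $j$ is odd or $1\le j\le2t$. For even $j\ge2t+2$,
$$0\le\epsilon_j\le2\delta\,\theta^jk^{-j/2}.\tag{4}$$
Let $\mu$ be the density of $z\in\{\pm1\}^{\mathcal E}$.

**Lemma 5.3.** *With probability at least $2/3$ over $\mathcal E$, we have $\|\mu^{=l}\|^2\le(8\sqrt l)^l$ for all $l\ge1$.*

*Proof.* The Fourier coefficient of $\mu$ at $F\subseteq\mathcal E$ vanishes unless every column of $F$ has even size. In that case it equals $\prod_i\epsilon_{|F_i|}$, where $F_i$ is row $i$ of $F$.

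Consider sets $F$ of size $l$ whose nonempty rows have sizes $j_1,\dots,j_s$, each at least $2t+2$. There are at most $m^s$ choices for the rows. Listing the columns row by row gives a sequence in $[n]^l$ in which each symbol occurs an even number of times. There are at most $(ln)^{l/2}$ such sequences.

By (3) and (4), these sets contribute at most
$$l^{l/2}\prod_{i=1}^s4m\delta^2(\theta^4/n)^{j_i/2}$$
to $\mathbb E_{\mathcal E}\|\mu^{=l}\|^2$. Since $\theta^4\le n$ and $j_i\ge2t+2$, each factor is at most $4c^2m\theta^4/n^{t+1}\le1$.

There are at most $2^l$ choices of $(j_1,\dots,j_s)$, so $\mathbb E_{\mathcal E}\|\mu^{=l}\|^2\le(2\sqrt l)^l$. By Markov's inequality, the claim fails at level $l$ with probability at most $4^{-l}$. These probabilities sum to $1/3$. ∎

### 5.3 Completeness

*Proof of Theorem 5.1.* We may assume $\log r\le n$, since otherwise the claimed gap is below $1$. Fix a pattern satisfying Lemmas 5.2 and 5.3, and project $\mathcal K$ onto the coordinates in $\mathcal E$.

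Note that $\delta m\ge c\,n^{t/2}\to\infty$. In the planted distribution, set
$$S=\frac{yx^T}{(2\delta m)^{1-b}\,n^a}$$
if $y$ has at most $2\delta m$ nonzero entries, and $S=0$ otherwise. Then $S\in\mathcal K$, and its entries lie in $[-1,1]$.

With probability at least $1/2$, the number of nonzero entries of $y$ lies in $[\delta m/2,2\delta m]$. Given $y$, each such row contributes $\beta k=\theta\sqrt k$ in expectation to $\langle yx^T,z\rangle$. Writing $W=\sqrt k\,m^bn^{-a}$, we obtain
$$\mathbb E\langle S,z\rangle\ge\tfrac18\,\theta\,\delta^bW=\Omega\big(\theta^{1-2tb}\,W\big).$$

Apply Theorem 4.1 with
$$J=\lceil\max(100,\ 8\log_2(r+1),\ 12\ell+4)\rceil,\qquad B=4J^{1/4},\qquad\varepsilon=(mn)^{-3},$$
and let $\mathcal S$ be the set of matrices satisfying Lemma 5.2. Lemma 5.3 gives the required bounds on $\mu$, and $1/\rho\le\Phi$. The additive error in Theorem 4.1 is at most $1$, while $h_{\mathcal K}(Y)\ge\|Y\|_{p\to q}\ge1$. Hence some $A\in\mathcal S$ satisfies
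$$h_{\mathcal K}(A)\ge\theta^{1-2tb}\,W/\Phi .$$

It remains to compare $W$ with the other three terms in Lemma 5.2. Put $\xi=4b\vartheta-(t+1)b+\frac12$. Up to constant factors, their ratios to $W$ are, in order,
$$n^{\xi-\lambda(1/2-a)},\qquad n^{\xi-\lambda(1/2-b)},\qquad n^{\lambda(1/2-b)-(1/2-a)} .$$
The first two are at most $1$ by (P3), and the third by (P2). Thus $\|A\|_{p\to q}\le O(\ell^4)\,W$. ∎

## 6 Gaps for $p\to q$ Norms

### 6.1 The $2\to q$ and $p\to p$ Norms

*Proof of Theorem 1.1.* Take $\lambda=0$ and $\vartheta=(2t+2-q)/8$. Then (P1) holds, and (P2) and (P3) hold with equality. Moreover $t+1-4\vartheta=q/2$, and $\vartheta(1-2t/q)$ is the stated exponent. ∎

*Proof of Theorem 1.2.* Let $t$ satisfy $2t<p$ and $t\le(p+2)/4$. Take $\vartheta=t/(p+2)$ and $\lambda=1-2\vartheta$. Then (P1) and (P2) hold, and (P3) holds with equality. After padding to a square matrix, the exponent in terms of $m$ is
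$$\frac{\vartheta(1-2t/p)}{t+1-4\vartheta}=\frac{1-2t/p}{p-2+(p+2)/t}.$$
The choice $t=1$ gives $(p-2)/(2p^2)$. For $p\ge16$, the choice $t=\lfloor\sqrt p\rfloor$ gives $(1-O(p^{-1/2}))/p$. ∎

### 6.2 The Remaining Norms via Embeddings and Duality

*Proof of Theorem 1.3.* It suffices to prove a gap of $m^{c'}/\Phi$ for some $c'>0$, and then take $c=c'/3$.

**Case $p>2$ and $q>2$.** Take $t=\lceil q/2\rceil-1$, so that $2t<q$ and $(t+1)b\ge\frac12$. Set
$$\lambda=\tfrac12-a>0,\qquad\vartheta=\min\Big(\tfrac14,\ \frac{\lambda\min(\frac12-a,\frac12-b)}{4b}\Big)>0 .$$
Conditions (P1)–(P3) hold, so Theorem 5.1 applies.

**Case $p\le2<q$, with $q$ not an even integer.** For $p=2$ this is Theorem 1.1. For $p<2$, take $T$ from Fact 2.2 with $s=p^*$. By duality, $T^T$ maps the unit ball of $\ell_p^{n'}$ onto a set containing the Euclidean unit ball. Also
$$\|AT^T\|_{p\to q}=\|TA^T\|_{q^*\to p^*}\le2\|A\|_{2\to q}.$$

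Given a relaxation $\mathcal K$ of the $p\to q$ norm of $m\times n'$ matrices, the set $\mathcal K'=\{ST:S\in\mathcal K\}$ is therefore a relaxation of the $2\to q$ norm. It has the same size, and $h_{\mathcal K'}(A)=h_{\mathcal K}(AT^T)$. So the gap of $\mathcal K$ is at least half that of $\mathcal K'$. Since $m$ and $n'$ are polynomial in $n$, Theorem 1.1 gives a polynomial gap.

**All other cases.** Any remaining pair has either $p<2$ and $q<2$, or $p<2\le q$ with $p^*$ not an even integer. Passing to $(q^*,p^*)$ gives one of the two cases above. ∎

### 6.3 A Matching Algorithm for Sparse Rows

**Proposition 6.1.** *Let $2<q<\infty$, and consider the $\infty\to q$ norm of matrices with at most $k$ nonzero entries per row.*

1. *It can be approximated within $O(k^{1/2-1/q})$ in polynomial time.*
2. *Let $k=\lceil n^\kappa\rceil$ with $0<\kappa\le2/(q+2)$, and let $m=\lfloor n^{2-2\kappa}\rfloor$. Every SDP relaxation of size $r$ has gap at least $k^{1/2-1/q}/\Phi$ on such $m\times n$ matrices.*

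*Proof.* For the first part, let $A_i$ denote the rows of $A$, and put
$$F=\max_{\|x\|_\infty\le1}\sum_i\|A_i\|_2^{q-2}\langle A_i,x\rangle^2 .$$
The maximum of a PSD quadratic form over the cube can be approximated within $\pi/2$ in polynomial time [Nes98]. Since $|\langle A_i,x\rangle|\le\sqrt k\,\|A_i\|_2$, we have
$$\|A\|_{\infty\to q}^q\le k^{(q-2)/2}F .$$
Conversely, averaging over random sign vectors $x$ gives $\sum_i\|A_i\|_2^q\le\|A\|^q_{\infty\to q}$. By Hölder's inequality,
$$F\le\Big(\sum_i\|A_i\|_2^q\Big)^{1-2/q}\|A\|_{\infty\to q}^2\le\|A\|^q_{\infty\to q}.$$

For the second part, apply Theorem 5.1 with $a=0$, $t=1$, $\vartheta=\kappa/2$ and $\lambda=1-\kappa$. Condition (P3) becomes $\vartheta\le1/(q+2)$, and the other two conditions are immediate. ∎
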